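\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Question}[Prop]{Question}
\theoremstyle{remark}
\newtheorem{Rem}[Prop]{Remark}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\diam}{diam}
\def\RR{{\mathbb R}}
\def\fl{\vartheta}
\def\dokaz{\noindent{\bf Proof. }}
\def\kraj{\hfill$\blacksquare$\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{Assouad-Nagata dimension of systolic complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A flag simplicial complex is {\it systolic} if it is connected, simply connected, and no vertex link contains an induced cycle of length $4$ or $5$. We give its vertex set the edge-path metric and prove
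\begin{Thm}\label{ThmA}
$\dim_{AN}(X^{(0)})\le n+1$ for every $n$-dimensional systolic, or just weakly systolic, complex $X$.
\end{Thm}
No local finiteness is assumed in \ref{ThmA}. The proof applies the Hurewicz Theorem of Brodskiy, Dydak, Levin and Mitra \cite{BDLM} to a map into the plane. For groups we obtain
\begin{Thm}\label{ThmB}
Every systolic group has finite Assouad-Nagata dimension. In particular, it has finite asymptotic dimension and Property A.
\end{Thm}
\ref{ThmB} answers a question of Blufstein, Chepoi, Gui and Osajda \cite{BCGO2}.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hyperbolic groups have finite asymptotic dimension (Gromov \cite{Gro}), and so do finite-dimensional CAT(0) cube complexes (Wright \cite{Wr}). The simplicial counterparts of CAT(0) cube complexes are the systolic complexes of Chepoi \cite{Che}, Haglund \cite{Hag}, and Januszkiewicz-\'Swi\k{a}tkowski \cite{JS}. A group is {\it systolic} if it acts properly and cocompactly on such a complex. For these groups even Property A, a consequence of finite asymptotic dimension, has required additional hypotheses. Blufstein, Chepoi, Gui and Osajda \cite{BCGO1} proved it for uniformly locally finite systolic complexes that are {\it fit}, which is a restriction on the size of metric intervals. In \cite{BCGO2} they study Assouad-Nagata dimension when the intervals are almost flat. In Section 5 of that paper they ask whether systolic groups, or at least the fit ones, have finite asymptotic or Assouad-Nagata dimension.

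We answer this question affirmatively, with no condition on intervals. The bound depends only on the dimension of the complex, and it is at most one more than the best possible bound (see \ref{Sharp}).

Our starting point is the Hurewicz Theorem of \cite{BDLM}, which rests on Kolmogorov's trick. It bounds the Assouad-Nagata dimension of the domain of a Lipschitz map whenever preimages of bounded sets can be covered with linear control. In \cite{Bon} and \cite{JL} it is applied to a real-valued function, such as the distance to a base point. We need a second coordinate, and constructing it is the main task. The model is the folding of a Euclidean building into an apartment (compare \cite{LS}). In place of apartments we use the flow towards the base point along the directed geodesics of \cite{JS}, and we count how many times this flow contracts a small ball around a given trajectory. The count is a Lipschitz function (Section \ref{SecFunnels}). On a set where it and the distance to the base point vary by at most $R$, all $R$-balls can be collapsed to sets of uniformly bounded diameter by one map that moves points by $O(R)$ (Sections \ref{SecRoots} and \ref{SecDim}).

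\section{Layers in weakly systolic complexes}

This section shows that the level sets of an interval behave like trees. Simplices are regarded as sets of vertices, and $d$ denotes the edge-path metric. A set of vertices is {\it convex} if it contains every geodesic joining two of its points.

\begin{Def}[\cite{Osa}, \cite{CO}]\label{DefWS}
Let $X$ be a connected flag complex. Given a vertex $o$ and a simplex $\sigma$ whose vertices are all at distance $t\ge1$ from $o$, let $\pi_o(\sigma)$ be the set of vertices that are at distance $t-1$ from $o$ and are adjacent to every vertex of $\sigma$. $X$ is {\it weakly systolic} if $\pi_o(\sigma)$ is a nonempty simplex for all such $o$ and $\sigma$.
\end{Def}

Systolic complexes are weakly systolic by \cite[Section 7]{JS}, and this is the only fact about them that our proof of \ref{ThmA} uses.

From now on $X$ is weakly systolic of dimension $n\ge1$ and $o$ is a fixed vertex. We write $|x|=d(o,x)$, $S_t=\{x\mid |x|=t\}$ and $\pi=\pi_o$. Note that $\pi$ reverses inclusions. A {\it descendant} of $x$ is a vertex on a geodesic from $x$ to $o$. A {\it shadow} of a path $x_0,\ldots,x_k$ in $S_t$ is a sequence $z_1,\ldots,z_k$ with $z_i\in\pi(x_{i-1}x_i)$. Since $z_i,z_{i+1}\in\pi(x_i)$, consecutive terms of a shadow are equal or adjacent.

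The next lemma is standard (see \cite{Che}, \cite{CO}).

\begin{Lem}\label{Basic}
\begin{itemize}
\item[a.] All balls are convex, and every $4$-cycle has a diagonal.
\item[b.] Any vertices $x,y$ have a common descendant $z$ with $|z|\ge\max(|x|,|y|)-d(x,y)$.
\end{itemize}
\end{Lem}

\dokaz a. As $o$ is arbitrary, it suffices to consider balls about $o$. A geodesic that leaves such a ball and returns has a subpath $x_{i-1},\ldots,x_{j+1}$ with ends in some $S_{t-1}$ and interior in $S_t$. Replacing $x_i,\ldots,x_j$ by a shadow (empty if $i=j$) shortens it, which is absurd. If $o,y,x,y'$ were a $4$-cycle without diagonals, then $\pi(x)$ would contain the nonadjacent vertices $y,y'$.

b. Use induction on $k=d(x,y)$. Assume $k\ge1$ and $t=|x|\ge|y|$. A geodesic $x_0,\ldots,x_k$ from $x$ to $y$ stays in the $t$-ball about $o$. If it lies in $S_t$, apply the inductive assumption to the ends of a shadow. Otherwise let $x_{m+1}$ be its first vertex in $S_{t-1}$. A shadow of $x_0,\ldots,x_m$ followed by $x_{m+1},\ldots,x_k$ joins a vertex $x'\in\pi(x)$ to $y$ in at most $k-1$ steps. Apply the inductive assumption to $x'$ and $y$.
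\kraj

\begin{Def}
A {\it layer} is the set of all descendants in $S_t$ of a vertex $x$, where $t\le|x|$. A path $x_0,\ldots,x_k$ is {\it taut} if $d(x_{i-1},x_{i+1})=2$ for $0<i<k$.
\end{Def}

A layer is the intersection of two balls, so it is convex. Each $\pi(y)$ has at most $n$ elements, so the layer of $x$ in $S_t$ has at most $n^{|x|-t}$ elements. Every singleton is a layer.

Layers were studied by Osajda and Przytycki \cite{OP}. Part b below is a form of their description of layers; it says that layers are Ptolemaic graphs (see \cite{How}).

\begin{Lem}\label{Taut}
Let $x_0,\ldots,x_k$ be a taut path in a layer $L\subset S_t$.
\begin{itemize}
\item[a.] Each of its shadows is a taut path in a layer.
\item[b.] It is a geodesic.
\end{itemize}
\end{Lem}

\dokaz a. A shadow $z_1,\ldots,z_k$ lies in the layer formed by the descendants of $L$ in $S_{t-1}$. By convexity of $L$, the vertices $x_{i-1}$ and $x_{i+1}$ have no common neighbor in $S_{t-1}$. Hence $z_i\ne z_{i+1}$, $z_i$ is not adjacent to $x_{i+1}$, and $z_{i+2}$ is not adjacent to $x_i$. Therefore $z_i\ne z_{i+2}$. These two vertices are not adjacent either, as otherwise $z_i,x_i,x_{i+1},z_{i+2}$ would be a $4$-cycle without diagonals.

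b. First observe that no $v\in L$ is adjacent to all vertices of a taut path $y_0,y_1,y_2,y_3$ in $L$. Otherwise we could choose a shadow with $z_1\in\pi(vy_0y_1)$ and $z_3\in\pi(vy_2y_3)$. Both would lie in the simplex $\pi(v)$, contrary to a.

Now consider a counterexample with $k$ minimal. Then $k\ge3$ and $d(x_0,x_i)=i$ for $i<k$. If $d(x_0,x_k)=k-2$, then $x_{k-2}$ and $x_k$ lie in the simplex $\pi_{x_0}(x_{k-1})$, contrary to tautness. So $d(x_0,x_k)=k-1$. Pick $v\in\pi_{x_0}(x_{k-1}x_k)$. It differs from $x_{k-2}$ and is adjacent to it, so we may pick $u\in\pi_{x_0}(vx_{k-2})$. By convexity $u,v\in L$. The path $u,x_{k-2},x_{k-1},x_k$ is taut and all its vertices are adjacent to $v$, a contradiction.
\kraj

\begin{Cor}\label{Tree}
Let $L$ be a layer.
\begin{itemize}
\item[a.] The ends of any path in $L$ are joined by a geodesic that uses only vertices of that path.
\item[b.] Suppose $x_0,\ldots,x_k$ is a geodesic in $L$, $u\in L$, and $a$ is an integer with $d(u,x_0)\le a\le k/2$. Then some geodesic from $u$ to $x_k$ ends with $x_{2a},\ldots,x_k$.
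\item[c.] Every nonempty convex subset of $L$ spans a contractible subcomplex of dimension at most $n-1$.
\end{itemize}
\end{Cor}

\dokaz a. A shortest path among those using only the given vertices is taut.

b. By induction it suffices to treat $a=1$, and we may assume $u$ is not on the geodesic. Let $x_i$ be the last vertex adjacent to $u$. Then $i\le2$ and $u,x_i,\ldots,x_k$ is taut.

c. An induced cycle of length at least $4$ would be a closed taut path, so the subset spans a finite connected chordal graph. Such a graph has a vertex whose neighbors form a simplex \cite{Dir}. Deleting these vertices one at a time collapses the subcomplex to a point. Finally, no simplex $\sigma\subset S_t$ with $t\ge1$ is maximal in $X$, as $\pi(\sigma)\ne\emptyset$.
\kraj

\section{The flow on spheres}

The sequence $x,\pi(x),\pi^2(x),\ldots$ is the directed geodesic of \cite{JS} from $x$ to $o$. Taking two steps at a time, we turn it into a map on vertices. We then show that this map can shorten a geodesic in a layer only near its ends.

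\begin{Def}
Put $V_t=S_{2t}$ and $V=\bigcup_{t\ge0}V_t$. The {\it height} of $x\in V_t$ is $h(x)=t$. For each $x\in V\setminus\{o\}$ choose $\fl x\in\pi(\pi(x))$. The {\it trajectory} of $x$ consists of the vertices $\fl^jx$ with $0\le j\le h(x)$.

Let $\delta$ be the edge-path metric of the graph spanned by $V_t$, with infinite values allowed. Given a layer $L\subset V_t$ and $j\le t$, let $L^j$ be the layer formed by the descendants of $L$ in $V_{t-j}$. Put
$$e(x,y)=d(x,y)-|x|+|y|.$$
\end{Def}

All layers below are contained in $V$, and $\fl^j$ is applied only to vertices of height at least $j$. On a layer $\delta=d$, by convexity. The function $e$ is nonnegative and satisfies $e(x,z)\le e(x,y)+e(y,z)$. It vanishes exactly when $y$ is a descendant of $x$.

\begin{Lem}\label{Flow}
Let $x,y\in V$.
\begin{itemize}
\item[a.] If $h(x)=h(y)$, then $\delta(\fl x,\fl y)\le\delta(x,y)$.
\item[b.] If $z\in\{x\}^j$, then $\delta(z,\fl^jx)\le j$.
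\item[c.] If $\delta(x,y)\le j$, then $\fl^jy$ is a descendant of $x$.
\item[d.] If $e(x,y)\le j$, then $\fl^{2j}y$ is a descendant of $x$.
\end{itemize}
\end{Lem}

\dokaz If $x,y\in V_t$ are adjacent, then $\fl x$ and $\fl y$ lie in the simplex $\pi^2(xy)$, which consists of descendants of $x$. This proves a. It also shows that $\fl$ lowers any positive finite $\delta$-distance to the set of descendants of $x$ in the current sphere, and c follows.

If $z\in\{x\}^1$, then $z\in\pi(x')$ for some $x'\in\pi(x)$, and $\fl x\in\pi(x')$ as well. This is b for $j=1$. The general case follows by induction from a.

In d, Lemma \ref{Basic} provides a common descendant of $x$ and $y$ at distance at least $|y|-j$ from $o$. Hence there is one, say $z$, in $\{y\}^j$. Now $\delta(z,\fl^jy)\le j$ by b, so $\fl^{2j}y$ is a descendant of $z$ by c.
\kraj

Pushing balls into intervals, as in c and d, is also the basis of the approach to Property A in \cite{SW} and \cite{BCGO1}.

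\begin{Def}
A quadruple $(x,p,q,y)$ is {\it aligned} if its vertices lie in one layer and $d(x,y)=d(x,p)+d(p,q)+d(q,y)$. We allow $p=q$.
\end{Def}

\begin{Prop}\label{Persist}
If $(x,p,q,y)$ is aligned, $d(x,p)\ge3$ and $d(q,y)\ge3$, then $(\fl x,\fl p,\fl q,\fl y)$ is aligned and $d(\fl p,\fl q)=d(p,q)$. In particular, $\fl$ lowers the distance between two vertices of a layer by at most $6$.
\end{Prop}

\dokaz Let $x_0,\ldots,x_k$ be a geodesic from $x$ to $y$ through $p$ and $q$, and let $z_1,\ldots,z_k$ be a shadow. For $0<i<k$ the vertex $\fl x_i$ is adjacent to $z_i$ and $z_{i+1}$. Thus $\fl x_1,\ldots,\fl x_{k-1}$ is a shadow of a shadow, hence a geodesic by \ref{Taut}. Apply \ref{Tree}b with $a=1$ at each of its ends. The result is a geodesic from $\fl x$ to $\fl y$ that has $\fl x_3,\ldots,\fl x_{k-3}$ as a subpath.
\kraj

\begin{Cor}\label{PersistLong}
If $(x,p,q,y)$ is aligned, $d(\fl^jx,\fl^jp)\ge3$ and $d(\fl^jq,\fl^jy)\ge3$, then $(\fl^jx,\fl^jp,\fl^jq,\fl^jy)$ is aligned and $d(\fl^jp,\fl^jq)=d(p,q)$.
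\end{Cor}

\dokaz By \ref{Flow}a the two inequalities hold at all earlier times.
\kraj

\section{Funnels and the second coordinate}\label{SecFunnels}

Here we construct a Lipschitz function $f$ on $V$ that has a definite slope along geodesics in layers. Like the counting functions of Epstein and Fujiwara \cite{EF}, it is defined as a maximum, which makes the Lipschitz property easy to check. Let $H(c,r)$ denote the closed $r$-ball about $c\in V$ in the metric $\delta$.

\begin{Def}
A pair $(c,c')$ in $V$ with $j=h(c)-h(c')\ge1$ is a {\it funnel} if $\fl^j(H(c,5))\subset H(c',4)$. A {\it chain of length $m$ for $x$} is a sequence $c_0,\ldots,c_m$ such that each $(c_{i-1},c_i)$ is a funnel and the trajectory of $x$ meets $H(c_0,4)$. Let $f(x)$ be the largest length of a chain for $x$.
\end{Def}

Clearly $0\le f(x)\le h(x)$. For a funnel $(c,c')$, Lemma \ref{Flow}a gives
\begin{equation}\label{Shrink}
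\fl^j(H(c,r))\subset H(c',r-1)\quad\text{for all integers } r\ge5.
\end{equation}

\begin{Lem}\label{Count}
Let $x,y\in V$.
\begin{itemize}
\item[a.] $0\le f(x)-f(\fl x)\le1$. If $h(x)=h(y)$, then $|f(x)-f(y)|\le\delta(x,y)$.
\item[b.] $|f(x)-f(z)|\le2j$ for $z\in\{x\}^j$, and $|f(x)-f(y)|\le5d(x,y)$.
\item[c.] If $f(x)-f(\fl^jx)>\delta(x,y)$, then $\delta(\fl^jx,\fl^jy)\le8$.
\item[d.] If $x=c_0,\ldots,c_m$ is a chain contained in the trajectory of $x$, then $f(x)\ge f(c_m)+m-4$.
\end{itemize}
\end{Lem}

\dokaz a. A chain for $\fl x$ is a chain for $x$. Deleting the first term of a chain of positive length for $x$ gives a chain for $\fl x$, and also for each vertex of $H(x,1)$.

b. The first inequality follows from a and \ref{Flow}b. For the second, let $r=d(x,y)$ and $h(x)\ge h(y)$. By \ref{Basic}, $x$ and $y$ have a common descendant $z$ of height $\max(h(y)-r,0)$. Then $|f(y)-f(z)|\le2r$ and $|f(x)-f(z)|\le3r$.

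c. Put $r=\delta(x,y)$ and take a longest chain $c_0,\ldots,c_m$ for $x$, so that $m>r$. We have $h(c_r)>h(\fl^jx)$, as otherwise $f(\fl^jx)\ge m-r$. Both trajectories meet $H(c_0,4+r)$, so by (\ref{Shrink}) both meet $H(c_r,4)$. From then on they are within $\delta$-distance $8$.

d. We may assume $k=f(c_m)\ge5$. Let $c'_0,\ldots,c'_k$ be a chain for $c_m$. The flow takes $H(c_m,5)$ into $H(c'_0,9)$ and then into $H(c'_5,4)$. Hence $c_0,\ldots,c_m,c'_5,\ldots,c'_k$ is a chain for $x$.
\kraj

If the flow removes a long piece from one end of a geodesic, then the trajectory of that end passes through many funnels.

\begin{Lem}\label{Eat}
Suppose $p$ lies on a geodesic from $x$ to $y$ in a layer, and $d(\fl^jp,\fl^jy)\ge3$. Put $\ell=d(x,p)-d(\fl^jx,\fl^jp)$.
\begin{itemize}
\item[a.] If $\ell\ge54$, then $(x,\fl^jx)$ is a funnel.
\item[b.] $f(x)-f(\fl^jx)\ge\ell/60-5$.
\end{itemize}
\end{Lem}

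\dokaz a. By \ref{Persist} we have $j>5$. Let $u\in H(x,5)$, and let primes denote images under $\fl^5$. By \ref{Flow} the vertices $u',x',p',y'$ lie in one layer and $d(u',x')\le5$. Also $d(x',p')\ge d(x,p)-30\ge24$, so by \ref{PersistLong} some geodesic from $x'$ to $y'$ passes through $p'$. Let $q$ be its vertex at distance $10$ from $x'$. Then $(x',q,p',y')$ is aligned, and so is $(u',q,p',y')$ by \ref{Tree}b.Let bars denote the images of these five vertices under $\fl^{j-5}$. We have
$$d(\bar q,\bar p)\le10+d(x,p)-54<d(x,p)-40\le d(q,p').$$
Since $d(\bar p,\bar y)\ge3$, Corollary \ref{PersistLong} forces both $d(\bar x,\bar q)\le2$ and $d(\bar u,\bar q)\le2$. Thus $\fl^ju\in H(\fl^jx,4)$.

b. Put $m=\lfloor\ell/60\rfloor$ and $j_0=0$. For $i<m$ let $j_{i+1}$ be the first time at which the distance between the trajectories of $x$ and $p$ is at least $54$ below its value at time $j_i$. Each such drop is less than $60$, so these times exist and $j_m\le j$. For $i<m$ the distance at time $j_i$ is at least $54$, so by \ref{PersistLong} the image of $p$ still lies between those of $x$ and $y$. By a, the vertices $\fl^{j_i}x$, $0\le i\le m$, form a chain. Apply \ref{Count}d and \ref{Count}a.
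\kraj

\begin{Thm}\label{Slope}
If $x$ and $y$ are joined by a path in a layer, and $f\ge m$ on that path, then
$$d(x,y)\le60\,(f(x)+f(y)-2m)+4000.$$
\end{Thm}

\dokaz By \ref{Tree}a we may assume the path is a geodesic. We may also assume $d(x,y)\ge15$. Let $j$ be the last time with $d(\fl^jx,\fl^jy)\ge15$, and let bars denote images under $\fl^j$. Then $d(\bar x,\bar y)\le20$ by \ref{Persist}.

Let $p$ and $q$ be the first vertices of the geodesic with $d(\bar x,\bar p)=3$ and $d(\bar x,\bar q)=12$, respectively. As $d(\bar q,\bar y)\ge3$, Corollary \ref{PersistLong} shows that $d(p,q)=d(\bar p,\bar q)=9$ and $12\le d(\bar p,\bar y)\le17$. Consequently $f(\bar p)\ge f(p)-9\ge m-9$ by \ref{Count}c.

Lemma \ref{Eat}b applies at each of the ends $z=x$ and $z=y$. It gives
$$f(z)\ge f(\bar z)+\frac{d(z,p)-17}{60}-5\ge f(\bar p)-17+\frac{d(z,p)}{60}-6\ge m+\frac{d(z,p)}{60}-32.$$
Add these two inequalities.
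\kraj

\begin{Cor}\label{NoPeak}
If $p$ lies on a geodesic from $x$ to $y$ in a layer, then $f(p)\le\max(f(x),f(y))+2000$.
\end{Cor}

\dokaz Suppose $f(p)>m=\max(f(x),f(y))$. Then $p$ lies on a subpath along which $f\ge m$ and at whose ends $f=m$. By \ref{Slope} that subpath has length at most $4000$.
\kraj

\section{Roots of layers}\label{SecRoots}

The flow alone need not collapse balls: in the equilaterally triangulated plane, trajectories can stay parallel for arbitrarily long. We will follow it by a move, within a layer, in the direction of decreasing $f$. To do so we need to know that nearby vertices usually agree on where $f$ is smallest.

\begin{Def}
Given a layer $L$, let $\mu(L)$ be the minimum of $f$ on $L$. A {\it root} of $L$ is a vertex at which this minimum is attained.
\end{Def}

By \ref{Count} and \ref{Slope},
\begin{equation}\label{Mu}
\mu(L)-2j\le\mu(L^j)\le\mu(L),
\end{equation}
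\begin{equation}\label{RootDist}
d(x,v)\le60\,(f(x)-\mu(L))+4000\quad\text{if $x\in L$ and $v$ is a root of $L$.}
\end{equation}

\begin{Lem}\label{Lineage}
If $v$ is a root of $L$ and $w$ is a root of $L^j$, then $e(v,w)\le140000$.
\end{Lem}

\dokaz Suppose not. Choose $a_0\in L$ and $a_{i+1}\in\{a_i\}^1$ so that $a_j=w$, and put $v_i=\fl^iv$. For every $i\le j$ we have
$$d(v_i,a_i)=e(v_i,a_i)\ge e(v,w)>140000.$$
On a geodesic from $v$ to $a_0$ take $p$ and $q$ at distances $130000$ and $130009$ from $v$. Put $p_i=\fl^ip$ and $q_i=\fl^iq$. Then $f(p)\ge f(v)+2100$ by (\ref{RootDist}), and $d(q_i,a_i)>9000$ for all $i\le j$.

We claim that $(v_i,p_i,q_i,a_i)$ is aligned and $d(p_i,q_i)=9$ for all $i\le j$. This is clear for $i=0$. Whenever it holds for $i$, Lemma \ref{Count}c gives
\begin{equation}\label{High}
f(p_i)\ge f(p)-9\ge f(v_i)+2091.
\end{equation}
In particular $d(v_i,p_i)\ge3$. If $i<j$, then by \ref{Persist} the quadruple $(v_{i+1},p_{i+1},q_{i+1},\fl a_i)$ is aligned and $d(p_{i+1},q_{i+1})=9$. As $d(\fl a_i,a_{i+1})\le1$, Corollary \ref{Tree}b allows us to replace $\fl a_i$ by $a_{i+1}$. The claim follows.

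Thus $p_j$ lies on a geodesic from $v_j$ to $w$. Since $f(w)\le f(v_j)$, inequality (\ref{High}) for $i=j$ contradicts \ref{NoPeak}.
\kraj

Put $K=150000$.

\begin{Lem}\label{Catch}
Let $x,y\in V_t$ with $d(x,y)\le r$, and let $w$ be a root of $\{x\}^s$. If $s\ge2r+240\,(f(x)-f(w))$, then $e(y,w)\le K$.
\end{Lem}

\dokaz For $i\le s$ choose a root $w_i$ of $\{x\}^i$, and put $\mu(i)=f(w_i)$ and $g(i)=e(y,w_i)$. Note that $g(0)\le r$. By \ref{Lineage} it suffices to find $i\le s$ with $g(i)\le8000$. Assume there is none.

Suppose $i'=i+2g(i)\le s$. The vertex $\fl^{2g(i)}w_i\in\{x\}^{i'}$ is a descendant of $y$ by \ref{Flow}d, so (\ref{RootDist}) yields $g(i')\le60(\mu(i)-\mu(i'))+4000$. As $g(i')>8000$, this implies
$$g(i')\le120\,(\mu(i)-\mu(i')).$$
Now put $i_0=0$ and $i_{k+1}=i_k+2g(i_k)$. If $i_k\le s$, then summing the above inequalities gives
$$i_{k+1}\le2r+240\,(\mu(0)-\mu(i_k))\le2r+240\,(f(x)-f(w))\le s.$$
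We have produced an infinite increasing sequence of integers in $[0,s]$, which is absurd.
\kraj

\begin{Thm}\label{Collapse}
Let $M=1300K$. Suppose $a$, $R\ge2K$ and $t\ge2001R$ are integers, and put $Z=\{x\in V_t\mid a\le f(x)\le a+R\}$. One can choose a vertex $\Psi(x)\in\{x\}^{2000R}$ for each $x\in Z$ so that
$$\delta(x,y)\le R\quad\text{implies}\quad d(\Psi(x),\Psi(y))\le M.$$
\end{Thm}

\dokaz Put $s=2000R$ and $b=a-2R$. For $x\in Z$ let
$$L_x=\{x\}^s,\qquad u_x=\fl^sx,\qquad m_x=\max(b,\mu(L_x)).$$
Among the vertices of $L_x$ at which $f\le m_x$, let $\Psi(x)$ be one nearest to $u_x$. Fix $x,y\in Z$ with $\delta(x,y)\le R$. By \ref{Flow}c both $u_x$ and $u_y$ lie in $L_x\cap L_y$.

\smallskip
{\it Step 1. There is $v_x\in L_x$ with $f(v_x)\le m_x$ and $e(y,v_x)\le K$.}

Let $w$ be a root of $\{x\}^{s-2R}$. If $f(w)\le b$, take $v_x=\fl^{2R}w$. It is a descendant of $y$ because $e(y,w)\le R$. If $f(w)>b$, then $\mu(L_x)>b-4R$ by (\ref{Mu}), so $f(x)-\mu(L_x)\le7R$. In that case any root of $L_x$ will do, by \ref{Catch}.

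\smallskip
Choose $v_y$ symmetrically. Since $\fl^{2K}v_y\in L_x^{2K}$, we get $m_y\ge f(v_y)\ge\mu(L_x)-4K$. Together with $m_y\ge b$ and the symmetric inequalities, this gives
\begin{equation}\label{Levels}
|m_x-m_y|\le4K.
\end{equation}

Follow a geodesic from $u_x$ to $v_x$ up to its first vertex $z_x$ with $f(z_x)\le m_x$, and call this initial segment $\alpha_x$. Then $f(z_x)=\min(f(u_x),m_x)$, and $f\ge f(z_x)$ on $\alpha_x$. Likewise $f(\Psi(x))=f(z_x)$, and $f\ge f(z_x)$ on a geodesic from $u_x$ to $\Psi(x)$. So \ref{Slope} gives
$$d(z_x,\Psi(x))\le4000.$$
Define $z_y$ and $\alpha_y$ in the same way, and let $\gamma\subset L_x$ be a geodesic from $u_x$ to $u_y$. Its length is at most $R$.

\smallskip
{\it Step 2. We have $|f(z_x)-f(z_y)|\le4K$, and $f\ge f(z_x)-8$ on $\gamma$.}

If $f(u_x)\ge a-R$, then $f\ge b$ on $\gamma$. Hence $f\ge m_x$ on $\gamma$, $f(z_x)=m_x$ and $f(z_y)=m_y$. If $f(u_x)<a-R$, then $f(x)-f(u_x)>R$, so $\gamma$ has length at most $8$ by \ref{Count}c. In both cases the assertion follows from (\ref{Levels}) and the formulas for $f(z_x)$ and $f(z_y)$.

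\smallskip
{\it Step 3. Conclusion.}

Balls about $x$ are convex, $e(x,u_y)=0$ and $e(x,v_y)\le K$. Hence $e(x,\cdot)\le K$ on $\alpha_y$. By \ref{Flow}, the image of $\alpha_x\cup\gamma\cup\alpha_y$ under $\fl^{2K}$ is a connected subset of the layer $L_x^{2K}$. On this subset $f\ge f(z_x)-6K$, while at $\fl^{2K}z_x$ and $\fl^{2K}z_y$ we have $f\le f(z_x)+4K$. By \ref{Slope} these two vertices are at most $1200K+4000$ apart. As $\fl^{2K}$ moves vertices by $4K$,
$$d(\Psi(x),\Psi(y))\le1200K+4000+8K+8000\le M.$$
\kraj

\section{Dimension of the coordinate function}\label{SecDim}

We recall the terminology of \cite{BDLM}. The {\it $r$-components} of a metric space are the maximal subsets in which any two points are joined by a finite sequence with steps at most $r$. A function $D$ is an {\it $m$-dimensional control function} of the space if, for each $r>0$, the space is a union of $m+1$ sets whose $r$-components have diameter at most $D(r)$. One writes $\asdim\le m$ if such a $D$ exists, $\asdim_{AN}\le m$ if one can take $D(r)=cr+c$, and $\dim_{AN}\le m$ if one can take $D(r)=cr$. The last two conditions coincide for the vertex set of a graph.

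\begin{Thm}[{Hurewicz Theorem, \cite[Section 8]{BDLM}}]\label{Hurewicz}
Let $F\colon Y\to Y'$ be a Lipschitz map of metric spaces and let $c>0$. Suppose that, for all $R>0$, every $A\subset Y$ with $\diam F(A)\le R$ has the $m$-dimensional control function $r\mapsto c(r+R+1)$. Then $\asdim_{AN}(Y)\le m+\asdim_{AN}(Y')$.
\end{Thm}

We will apply it to $F=(h,f)\colon V\to\RR^2$, which is Lipschitz by \ref{Count}b. Points of a simplicial complex will be viewed as vectors of barycentric coordinates, with the $\ell^1$-norm.

\begin{Lem}\label{Carrier}
Given $N$, let $P$ be the simplicial complex whose simplices are the nonempty subsets of those layers that have at most $N$ vertices. There are a number $\Lambda$, depending only on $N$, and a map $g\colon P\to X$ with the following property. On each simplex $T$ of $P$ the map $g$ is $\Lambda$-Lipschitz and takes values in the subcomplex $C(T)$ spanned by the convex hull of $T$.
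\end{Lem}

\dokaz Each $C(T)$ has at most $N$ vertices and is contractible by \ref{Tree}c. Also $C(T')\subset C(T)$ for $T'\subset T$. Let $g$ be the identity on vertices and extend it piecewise linearly, one skeleton at a time. At each stage fix one solution for every isomorphism type of extension problem $\partial T\to C(T)$, and use it for all simplices of that type. By induction only finitely many types can occur at each of the at most $N$ stages, so the Lipschitz constants are bounded in terms of $N$.
\kraj

\begin{Prop}\label{Fibers}
$F$ satisfies the hypothesis of \ref{Hurewicz} with $m=n-1$.
\end{Prop}

\dokaz Let $N=n^{4M}$ and take $P$, $g$, $\Lambda$ from \ref{Carrier}. Suppose $A\subset V$ is nonempty, $\diam F(A)\le R$, and $r>0$. Put
$$\rho=\lceil(M+8n^2N\Lambda)(r+R+1)\rceil,\qquad t=\min h(A)-\rho.$$
It suffices to split $A$ into $n$ sets whose $r$-components have diameter at most $50000\rho+2N$. If $t<10000\rho$, then $\diam A\le50000\rho$. So assume $t\ge10000\rho$.

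For $x\in A$ let $\hat x$ be the vertex of height $t$ on its trajectory. Since $h(x)-t\le2\rho$, the values $f(\hat x)$ lie in an interval of length $3\rho$. If $x,y\in A$ and $d(x,y)\le\rho$, then $x$ and $y$ have a common descendant in $V_t$ by \ref{Basic}, so $\delta(\hat x,\hat y)\le4\rho$ by \ref{Flow}b. Apply \ref{Collapse} with $4\rho$ in place of $R$, and put
$$\Phi(x)=\fl^{2M}\Psi(\hat x).$$
Then $d(x,\Phi(x))\le17000\rho$. If $d(x,y)\le\rho$, then $\Phi(y)\in\{\Psi(\hat x)\}^{2M}$ by \ref{Flow}d, and this layer has at most $N$ vertices. Thus $\Phi$ maps every nonempty subset of $A$ of diameter at most $\rho$ to a simplex of $P$.

For $v\in\Phi(A)$ put $\phi_v(x)=\max(0,\rho/4-d(x,\Phi^{-1}(v)))$. Define $p\colon A\to P$ by normalizing the vector $(\phi_v(x))_v$, whose norm is at least $\rho/4$. Suppose $d(x,y)\le r$. As $r\le\rho/2$, the points $p(x)$ and $p(y)$ lie in one simplex, and $\|p(x)-p(y)\|\le8Nr/\rho$. Therefore
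\begin{equation}\label{Slow}
\|gp(x)-gp(y)\|<1/n^2\quad\text{if } d(x,y)\le r.
\end{equation}

By \ref{Tree}c the point $gp(x)$ has at most $n$ nonzero coordinates, and they belong to vertices within distance $N$ of $\Phi(x)$. List the coordinates as $\xi_1\ge\ldots\ge\xi_n\ge\xi_{n+1}=0$. Since $\sum_{i=1}^n i(\xi_i-\xi_{i+1})=1$, we can choose $i\le n$ with $\xi_i-\xi_{i+1}\ge1/n^2$. Put $x$ in the set $A_i$, and let $\sigma(x)$ be the set of vertices carrying the $i$ largest coordinates. By (\ref{Slow}), $\sigma$ is constant on each $r$-component of $A_i$. Every vertex of $\sigma(x)$ is within distance $17000\rho+N$ of $x$, so these components have diameter at most $34000\rho+2N$.
\kraj

\noindent{\bf Proof of Theorem \ref{ThmA}.} By \ref{Hurewicz} and \ref{Fibers},
$$\asdim_{AN}(V)\le(n-1)+\asdim_{AN}(\RR^2)=n+1.$$
Every vertex of $X$ is within distance $1$ of $V$. Hence $\dim_{AN}(X^{(0)})=\asdim_{AN}(X^{(0)})\le n+1$.
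\kraj

\section{Assouad-Nagata dimension of systolic groups}

\begin{Thm}\label{Groups}
Let a finitely generated group $G$ act by simplicial automorphisms on an $n$-dimensional weakly systolic complex.
\begin{itemize}
\item[a.] If the action is metrically proper, then $\asdim(G)\le n+1$.
\item[b.] If it is also cobounded, then $\dim_{AN}(G)\le n+1$ for every word metric on $G$.
\end{itemize}
\end{Thm}

\dokaz An orbit map is a coarse embedding in case a and a quasi-isometry in case b. Apply \ref{ThmA}.
\kraj

Finitely generated groups of finite asymptotic dimension have Property A \cite{HR}, so \ref{ThmB} follows. Those of finite Assouad-Nagata dimension have Hilbert space compression exponent $1$ \cite{Gal}. This gives

\begin{Cor}
Every systolic group has Hilbert space compression exponent $1$.
\end{Cor}

\begin{Rem}\label{Sharp}
For each $n$, Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} constructed a closed $n$-dimensional pseudomanifold whose universal cover is systolic. Its fundamental group has a finite classifying space and cohomological dimension $n$, hence asymptotic dimension at least $n$ \cite[Corollary 4.11]{Dr}. So the bound in \ref{ThmA} cannot be lowered below $n$. We do not know whether $n+1$ is attained.
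\end{Rem}

\begin{Question}
Does $\dim_{AN}(X^{(0)})\le\dim(X)$ hold for every systolic complex $X$?
\end{Question}

\begin{Question}
Layers in Helly graphs need not resemble trees. Does every Helly graph of bounded degree admit a Lipschitz map to some $\RR^k$ that satisfies the hypothesis of \ref{Hurewicz} for some $m$?
\end{Question}

\end{document}
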